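# The Bombieri–Vinogradov theorem for nilsequences beyond level one third

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bombieri–Vinogradov estimates for the Möbius, Liouville and von Mangoldt functions twisted by nilsequences. They save any power of $\log X$, and both the residue class and the nilsequence may depend on the modulus. In degree $s$ the level of distribution is $\frac13+\frac1{3(2^{s+1}-1)}$, which is $4/9$ for linear phases. For smooth moduli it is $1/2$ in every degree. The previous level with this saving and uniformity was $1/4$.

## 1. Introduction

Write $\mathcal L=\log X$. Let $\Psi_s(d,T)$ be the class of sequences $\psi(r)=\Phi(g(r)\Gamma)$, where:

- $G/\Gamma$ is a nilmanifold of dimension at most $d$, with a filtration of degree at most $s$ and a $T$-rational Mal'cev basis;
- $g$ is a polynomial sequence adapted to the filtration;
- $\|\Phi\|_{\rm Lip}\le1$.

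The definitions are those of [GT1]. Given $s,d,A$, put
$$
\mathcal D_f(q)=\max_{\substack{0\le a<q\\(a,q)=1}}\ \max_{y\le X}\ \sup_{\psi\in\Psi_s(d,\mathcal L^A)}\Bigg|\sum_{\substack{n\le y\\ n\equiv a\ (q)}}f(n)\,\psi\Big(\frac{n-a}q\Big)\Bigg| .
$$
The class $\Psi_s(d,T)$ is closed under $r\mapsto qr+a$, so this also controls twists by $\psi(n)$. As a model for the primes we use
$$
\Lambda^\sharp(n)=\frac{\mathcal P}{\varphi(\mathcal P)}1_{(n,\mathcal P)=1},\qquad \mathcal P=\prod_{p\le w}p .
$$

### Previous results

The following results were stated for complexity $\mathcal L$ and $y=X$.

Shao [S] proved that if $f\in\{\mu,\lambda\}$ and $10Q^2\le X$, then
$$
\mathcal D_f(q)\ll \frac XQ\cdot\frac{\log\log X}{\log(X/Q^2)} \tag{1.1}
$$
for all but $Q\mathcal L^{-A}$ moduli $q\in[Q,2Q)$. His method saves less than one logarithm and does not apply to the primes.

Shao and Teräväinen [ST] saved an arbitrary power of $\mathcal L$, for both $\mu$ and $\Lambda$, at the following levels:

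- $1/4$, when the residue class and the nilsequence may depend on $q$;
- $1/3$, when the nilsequence is fixed;
- $1/2$, when both are fixed and the absolute values are replaced by well-factorable weights.

For linear phases the last two results are due to Todorova and Tolev [TT] and to Matomäki [M], respectively. To my knowledge these are the best known levels.

### New results

Put
$$
D=2^{s+1},\qquad \vartheta_s=\frac{D}{3(D-1)} .
$$
Thus $\vartheta_1=4/9$, $\vartheta_2=8/21$, $\vartheta_3=16/45$, and $\vartheta_s>1/3$ for all $s$.

In both theorems we fix $s,d,A\ge1$ and $0<\varepsilon<1/10$. The function $f$ is $\mu$, $\lambda$ or $\Lambda-\Lambda^\sharp$. We allow any $w$ with $\mathcal L^{A'}\le w\le\exp(\mathcal L^{1/10})$, where $A'$ is sufficiently large in terms of $s,d,A,\varepsilon$.

**Theorem 1.** We have
$$
\sum_{q\le X^{\vartheta_s-\varepsilon}}\mathcal D_f(q)\ll_{s,d,A,\varepsilon}X\mathcal L^{-A}.
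$$

**Theorem 2.** With $\eta=\varepsilon/(4sd)$, we have
$$
\sum_{\substack{q\le X^{1/2-\varepsilon}\\ p\mid q\,\Rightarrow\, p\le X^\eta}}\mathcal D_f(q)\ll_{s,d,A,\varepsilon}X\mathcal L^{-A}.
$$

Theorem 1 raises the level $1/4$ of [ST] to $\vartheta_s$. In every degree it also passes the level $1/3$ known for a single fixed nilsequence. For example,
$$
\sum_{q\le X^{4/9-\varepsilon}}\max_{(a,q)=1}\sup_{\alpha\in\mathbb R}\Bigg|\sum_{\substack{n\le X\\ n\equiv a\ (q)}}(\Lambda-\Lambda^\sharp)(n)e(\alpha n)\Bigg|\ll X\mathcal L^{-A}.
$$
By Markov's inequality and the Fourier formula for the $U^2$ norm, it follows for $Q\le X^{4/9-\varepsilon}$ that
$$\max_{(a,q)=1}\|f(q\cdot+a)\|_{U^2(X/q)}\le\mathcal L^{-A}$$
for all but $O(Q\mathcal L^{-A})$ moduli $q\le Q$.

Theorem 2 covers a positive proportion of the moduli up to $X^{1/2-\varepsilon}$. For the moduli in either theorem, the saving in (1.1) is replaced by $\mathcal L^{-A}$ and the estimate extends to the primes. For general moduli between $X^{\vartheta_s}$ and $X^{1/2}$ we do not improve (1.1). As usual, the constants are ineffective.

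### Method

The main new result is a Type II estimate in which the shorter variable may be as small as $Q^{1-1/D}X^{\varepsilon/4}$. Cauchy–Schwarz produces two moduli $q,q'$. The argument of [S] then sums along progressions modulo $[q,q']$, but in our range these are too short.

We instead sum over grids $n+qx+q'y$, and remove the nilsequence attached to $q'$ with a Gowers norm in $y$. What remains is an approximate polynomial relation on a family of lattices. We convert this into an exact congruence, which has too few solutions.

The use of two directions is in the spirit of concatenation [TZ], and the treatment of the sparse majorant follows ideas from [GT3] and [CFZ]. Lemma 6 is a variant of the descent on degrees in [S]. For Theorem 2 we keep a divisor of $q$ outside Cauchy–Schwarz, as in [BFI], [M] and [ST]. The new point there is to choose the divisor according to the nilsequence.

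## 2. Setup and quoted facts

Implied constants, including exponents $O(1)$, depend only on $s,d,\varepsilon$ unless indicated. So does $\kappa>0$, which may change from line to line. We take $X$ large in terms of all fixed parameters.

We write $[N]=\mathbb Z\cap[1,N]$, $\|\theta\|$ for the distance to $\mathbb Z$, and $|\cdot|$ for the sup norm of a vector. For an integer vector $k$, $(q,k)$ is the gcd of $q$ and all the coordinates of $k$. Throughout,
$$
1\le Q\le X^{1/2-\varepsilon},\qquad R=X/Q,\qquad \mathcal L\le T\le\exp(\mathcal L^{1/2}).
$$
Thus $R/Q\ge X^{2\varepsilon}$, and every fixed power of $T$ is $X^{o(1)}$.

A modulus $q$ is **$T$-regular** if both $\tau(q)$ and the squarefull part of $q$ are at most $T$.

A function $\phi$ on $\mathbb Z$ is **$(T,B)$-minor** if $\phi(r)=1_P(r)\Phi(g(r)\Gamma)$, where:

- $P\subset[R]$ is an arithmetic progression;
- the nilsequence lies in $\Psi_s(d,T)$ and $\int\Phi=0$;
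- $(g(r)\Gamma)_{r\in[R]}$ is totally $T^{-B}$-equidistributed.

We use the following results of Green and Tao.

**(N1) Basic structure** [GT1, §2, Lemma 6.7, Corollary 6.8, Appendix A]. The class $\Psi_s(d,T)$ is closed under conjugation and integer affine substitutions. A product of $k=O(1)$ members is $T^{O(1)}$ times a member of $\Psi_s(kd,T^{O(1)})$, defined on the product nilmanifold.

The Mal'cev coordinates of $g(r)$ have the form $\sum_{j=0}^s\gamma_jr^j$ with $\gamma_j\in\mathbb R^d$, after padding with zeros. We write $\gamma_j(\phi)$ for the vectors attached to a minor function $\phi$. A horizontal character is the scalar product of the coordinates with an integer vector $\xi$, and its Lipschitz constant is $(T|\xi|)^{O(1)}$.

**(N2) Quantitative Leibman theorem** [GT1, Theorem 2.9; see [ST, §3] for this form]. Let $\psi\in\Psi_s(d,Y)$ with $\int\Phi=0$. Suppose that $|\sum_{x\in P}\psi(x)|\ge H/Y$ for some progression $P\subset[H]$. Then there is a horizontal character $\xi\ne0$ with
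$$|\xi|\le Y^{O(1)},\qquad\|\xi\cdot\gamma_j\|\le Y^{O(1)}H^{-j}\quad(1\le j\le s).$$

**(N3) Vertical characters** [GT1, proof of Lemma 3.7, and §7]. Let $\psi\in\Psi_s(d,T)$ and $0<\delta<1/2$. Then $\psi$ is uniformly within $\delta$ of a finite sum $\sum c_i\psi_i$ with $\sum|c_i|\le(T/\delta)^{O(1)}$, where
$$\psi_i(\cdot+h)\overline{\psi_i}\in\Psi_{s-1}\big(2d,(T/\delta)^{O(1)}\big)\quad\text{for all } h\in\mathbb Z.$$
Nilsequences of degree $0$ are constants.

**(N4) Factorization** [GT1, Theorem 1.19, in the form derived in [GT2, §2]]. Let $K\ge2$, $B\ge1$ and $\psi\in\Psi_s(d,K)$. There is a power of two $T\in[K,K^{O_B(1)}]$ and a partition of $[R]$ into at most $T$ progressions $P$, each of step at most $T$, such that
$$\psi=c_P+T\phi_P+O(1/K)\quad\text{on }P.$$
Here $|c_P|\le1$ and $\phi_P$ is $(T,B)$-minor.

A **$(T,B)$-family** consists of a set $\mathcal Q\subset[Q,2Q)$ of $T$-regular moduli, reduced residues $0\le a_q<q$, and $(T,B)$-minor functions $\phi_q$, such that
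$$
F_q(n)=1_{n\equiv a_q\ (q)}\,\phi_q\big((n-a_q)/q\big)
$$
is supported on $[X]$. For such a family put
$$\mathcal S(f)=\sum_{q\in\mathcal Q}\Big|\sum_nf(n)F_q(n)\Big|.$$

**Proposition 3.** There is $B=B(s,d,\varepsilon)$ such that the following holds for every $(T,B)$-family. Let $|\alpha|,|\beta|\le1$, with $\alpha$ supported on $(M/2,M]$. Then $\mathcal S(\alpha*\beta)\ll X/T$ in each of these cases:

1. $1\le M\le X^{1/3}$, and $\beta$ is the indicator function of an interval.
2. $X^{1/3-\varepsilon/2}\le M\le X^{1/2}$, and $Q\le X^{\vartheta_s-\varepsilon}$.
3. $X^{1/3-\varepsilon/2}\le M\le X^{1/2}$, and every $q\in\mathcal Q$ is $X^\eta$-smooth.

Sections 3–6 prove this proposition. In those sections $N=2X/M$.

## 3. Lemmas on nilsequences, and Type I sums

For a function $F$ on $[H]$, extended by zero, define
$$
\|F\|_{U^k}^{2^k}=H^{-k-1}\sum_{y\in\mathbb Z,\ h\in\mathbb Z^k}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F(y+\omega\cdot h).
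$$
Here $\mathcal C$ is complex conjugation and $|\omega|=\sum\omega_i$. Write $\|F\|_U=\|F\|_{U^{s+1}}$. Functions on $\mathbb Z$ are restricted to $[H]$ before this norm is taken. Recall that $|\mathbb E_{[H]}F|\ll\|F\|_U$.

We need the following standard inequality for unbounded $F$.

**Lemma 4.** Let $H\le X$, let $P\subset[H]$ be a progression, and let $\psi\in\Psi_s(d,T)$ and $0<\delta<1/2$. For every $F:[H]\to\mathbb C$,
$$
|\mathbb E_{[H]}F1_P\psi|\le\delta\,\mathbb E_{[H]}|F|+(T/\delta)^{O(1)}\|F\|_U .
$$

*Proof.* First take $P=[H]$ and induct on $s$. The case $s=0$ is trivial. Apply (N3) with $\delta/2$, and put $F_h=F(\cdot+h)\overline F$. Expanding the square and using the induction hypothesis with a parameter $\delta'$ gives
$$
|\mathbb EF\psi_i|^2\le\delta'(\mathbb E|F|)^2+\Big(\frac T{\delta\delta'}\Big)^{O(1)}\frac1H\sum_h\|F_h\|_{U^s}.
$$
By Hölder's inequality, $H^{-1}\sum_h\|F_h\|_{U^s}\ll\|F\|_{U^{s+1}}^2$. Take $\delta'$ to be a large power of $\delta/T$, take square roots, and sum against $|c_i|$.

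For general $P$, apply this to $F1_P$. The norm $\|\cdot\|_U$ is invariant under multiplication by linear phases, and $\|\widehat{1_P}\|_{L^1(\mathbb R/\mathbb Z)}\ll\mathcal L$. Hence $\|F1_P\|_U\ll T\|F\|_U$. ∎

**Lemma 5.** There is a constant $C_0$ with the following property. Let $V\ge2$, $Z\ge1$ and $1\le j\le s$. Let $P$ be a real polynomial of degree at most $j$, with $z^j$-coefficient $\theta$. Suppose that $\|P(z)\|\le\delta\le V^{-C_0}$ for at least $Z/V$ integers $z\in[Z]$. Suppose also that either $Z\ge V^{C_0}$ or $P(z)=\theta z^j$. Then some positive integer $t\le V^{O(1)}$ satisfies
$$\|t\theta\|\le V^{O(1)}\delta Z^{-j}.$$

*Proof.* For $Z\ge V^{C_0}$ this is the leading coefficient case of [GT1, Lemma 4.5]. Otherwise take $t=z^j$ for any one of the given $z$. ∎

Define the **height** of $\theta\in\mathbb R$ in degree $j$ by
$$
\operatorname{ht}_j(\theta)=\min_{t\in\mathbb N}\max\big(t,\ R^j\|t\theta\|\big).
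$$
Note that $\operatorname{ht}_j(\theta)\le t\operatorname{ht}_j(t\theta)$ for $t\in\mathbb N$.

**Lemma 6.** Let $C\ge1$ and $T\le Y\le T^C$, and let $B$ be large in terms of $C$. There are $V_1,\dots,V_s\in[Y,Y^{O_C(1)}]$, depending only on $Y,C,s,d$, with the following property.

Let $k\le D$, and let $\phi_1,\dots,\phi_k$ be $(T,B)$-minor. Let $r_i\in\mathbb Z$ and $m_i\in[8R/H]$, and let $P\subset[H]$ be a progression. Suppose that
$$
\Big|\sum_{x\in P}\prod_{i\le k}\phi_i(r_i+m_ix)\Big|\ge H/Y.
$$
Then there are $j\in[s]$ and numbers
$$\theta_i\in\Theta_j(\phi_i):=\{\xi\cdot\gamma_j(\phi_i):\xi\in\mathbb Z^d,\ |\xi|\le V_j\}$$
such that
$$
\Big\|\sum_{i\le k}\theta_im_i^j\Big\|\le V_jH^{-j},\qquad\max_i\operatorname{ht}_j(\theta_i)>V_j^C .
$$

The set $\Theta_j(\phi_i)$ has at most $(3V_j)^d$ elements and does not depend on the $r_i$ or $m_i$. In each application we will show that the heights are at most $V_j^{O(1)}$, with an exponent independent of $C$. This is a contradiction once $C$ is large.

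*Proof.* The sum is nonzero, so $|r_i|\ll R$. Apply (N2) on the product nilmanifold. We obtain $Y_0=Y^{O(1)}$, which we take to be at least $Y$, and horizontal characters $\xi_i$, not all zero, with $|\xi_i|\le Y_0$. The numbers $\gamma_{i,l}=\xi_i\cdot\gamma_l(\phi_i)$ satisfy
$$
\Big\|\sum_i\sum_{l\ge j}\binom lj\gamma_{i,l}\,m_i^jr_i^{l-j}\Big\|\le Y_0H^{-j}\qquad(1\le j\le s). \tag{3.1}
$$
Define, by downward recursion,
$$Z_j=\prod_{j<l\le s}V_l^{D(C+1)},\qquad V_j=Y_0^2Z_j.$$
Let $j$ be the largest index such that $\operatorname{ht}_j(\gamma_{i,j})>V_j^{C+1}$ for some $i$. Put $j=0$ if there is none. Multiplying denominators, we find $t\le Z_j$ with
$$\|t\gamma_{i,l}\|\le Z_jR^{-l}\qquad\text{for all } i\text{ and all } l>j.$$

Suppose that $j=0$, and choose $i$ with $\xi_i\neq0$. The exponential of the character $t\xi_i$ has mean zero and Lipschitz norm $Y^{O_C(1)}$. Along the orbit defining $\phi_i$, it stays within $1/2$ of a unimodular constant for $r\le R/(100sZ_0)$. This contradicts total equidistribution when $B$ is large.

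Thus $j\ge1$. Put $\theta_i=t\gamma_{i,j}\in\Theta_j(\phi_i)$ and multiply (3.1) by $t$. Modulo $1$, each term with $l>j$ is
$$O\big(Z_jR^{-l}(R/H)^jR^{l-j}\big)=O(Z_jH^{-j}).$$
This gives the required relation. Finally, some $\theta_i$ has height greater than $V_j^{C+1}/Z_j\ge V_j^C$. ∎

**Proof of Proposition 3(1).** Fix $q$ and put $H=\lceil N/Q\rceil$. Only $m$ coprime to $q$ contribute. For these,
$$\sum_n\beta(n)F_q(mn)=\sum_{x\in P_m}\phi_q(r_m+mx)$$
for some integer $r_m$ and some interval $P_m\subset[H]$. It suffices to show that this sum has modulus at least $H/T$ for fewer than $M/T$ values of $m$.

Suppose not, and apply Lemma 6 with $k=1$ and $Y=T$. By pigeonholing, there are $j$ and $\theta$ such that, with $V=V_j$, we have $\operatorname{ht}_j(\theta)>V^C$, and $\|\theta m^j\|\le VH^{-j}$ for at least $MV^{-O(1)}$ values $m\in[M]$. Since $MH\asymp R$, Lemma 5 gives $\operatorname{ht}_j(\theta)\le V^{O(1)}$. This is a contradiction. ∎

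## 4. Two arithmetic lemmas

Let $\sigma=(\sigma_i)$ be a tuple of at most $D$ distinct integers, one of which is $0$. Put $\Delta(\sigma)=\prod_{i<i'}|\sigma_i-\sigma_{i'}|$.

Call $u\bmod q$ *admissible* if every $1+u\sigma_i$ is a unit modulo $q$. In that case let $v(u)$ be an integer vector with
$$v_i(u)\equiv(1+u\sigma_i)^{-1}\pmod q.$$
Sums over $u$ always run over admissible classes.

**Lemma 7.** If $q$ is $T$-regular, $1\le j\le s$, and $k$ is an integer vector, then
$$
\sum_u\Big(q,\sum_ik_iv_i(u)^j\Big)\le T^{O(1)}\,q\,(q,\Delta(\sigma))\,(q,k).
$$
In particular, the congruence $\sum_ik_iv_i(u)^j\equiv0\pmod q$ has at most $T^{O(1)}(q,\Delta(\sigma))(q,k)$ solutions $u$.

*Proof.* The sum factors over the prime powers $p^e\,\|\,q$. If $e\ge2$ or $p\mid\Delta(\sigma)(q,k)$, use the trivial bound $p^{2e}$.

For the other primes, consider the binary form
$$\sum_ik_i\prod_{i'\ne i}(b+c\sigma_{i'})^j.$$
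It is nonzero modulo $p$, as one sees by evaluating it at $(b,c)=(-\sigma_i,1)$ for an $i$ with $p\nmid k_i$. Setting $(b,c)=(1,u)$ shows that the congruence has at most $jD$ solutions modulo $p$. The local factor is therefore at most $(jD+1)p$. Finally, $\prod_{p\mid q}(jD+1)\le\tau(q)^{O(1)}$. ∎

We also record that, for all $Z>0$ and vectors $k$ with at most $D$ coordinates,
$$
\sum_{0<|k|\le Z}(q,k)\le\sum_{n\mid q,\ n\le Z}n\,(3Z/n)^D\ll\tau(q)Z^D. \tag{4.1}
$$

The next lemma turns an approximate relation into a congruence.

**Lemma 8.** Let $q\in[Q,2Q)$ and $\ell=q^{1-1/D}$. Let $v\in\mathbb Z^D$ have all its coordinates coprime to $q$, and put $L=\mathbb Zv+q\mathbb Z^D$. Suppose that
$$2\le V\le X^{o(1)},\qquad\min(H,M/\ell)\ge X^\kappa,\qquad MH\asymp R,$$
and that $L$ has a basis $b_1,\dots,b_D$ with $|b_i|\le V\ell$.

Let $P(m)=\sum_i\theta_im_i^j$ with $1\le j\le s$. Suppose that $\|P(m)\|\le VH^{-j}$ for at least $V^{-1}(M/\ell)^D$ points $m\in L\cap[M]^D$. Then there are a positive integer $t\le V^{O(1)}$ and $k\in\mathbb Z^D$ such that
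$$
|t\theta_i-k_i/q|\le V^{O(1)}R^{-j}\quad(1\le i\le D),\qquad\sum_ik_iv_i^j\equiv0\pmod q .
$$

*Proof.* The covolume of $L$ is $q^{D-1}=\ell^D$. By Cramer's rule,
$$
\text{the coordinates of any } m\in\mathbb R^D\text{ in the basis }(b_i)\text{ have size at most }V^{O(1)}|m|/\ell. \tag{4.2}
$$

Let $b$ be a nonempty sum of at most $j$ basis vectors, with repetitions allowed. Put $Z=\lfloor M/\ell\rfloor$. For every $z\in[Z]$, each of the given points can be written as $m+zb$ with $m\in L$ and $|m|\ll VM$. By (4.2) there are at most $V^{O(1)}(M/\ell)^D$ such $m$. Hence one of them satisfies $\|P(m+zb)\|\le VH^{-j}$ for at least $ZV^{-O(1)}$ values $z\in[Z]$.

The $z^j$-coefficient of $P(m+zb)$ is $P(b)$. Apply Lemma 5 for each of the $O(1)$ choices of $b$, and multiply the resulting integers. We obtain $t_0\le V^{O(1)}$ with
$$\|t_0P(b)\|\le V^{O(1)}(\ell/R)^j\qquad\text{for all such } b.$$

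Consider the symmetric multilinear form
$$\widetilde P(m^{(1)},\dots,m^{(j)})=\sum_i\theta_im_i^{(1)}\cdots m_i^{(j)},$$
and put $t=j!\,t_0$. By polarization,
$$\|t\widetilde P(b_{i_1},\dots,b_{i_j})\|\le V^{O(1)}(\ell/R)^j\qquad\text{for all } i_1,\dots,i_j.$$
Let $E$ be the real multilinear form whose value on each tuple of basis vectors is $t\widetilde P$ minus the nearest integer. Then $t\widetilde P-E$ is integer-valued on $L^j$. By (4.2), the coefficients of $E$ in the standard basis $(e_i)$ have size at most $V^{O(1)}R^{-j}$.

We have $qe_i\in L$. If $i_1,\dots,i_j$ are not all equal, then $\widetilde P(qe_{i_1},\dots,qe_{i_j})=0$. So $E(qe_{i_1},\dots,qe_{i_j})$ is an integer of size at most $V^{O(1)}(q/R)^j<1$, and it vanishes. Therefore $E$ is diagonal, and
$$
t\widetilde P-E=\sum_i\zeta_i\,m_i^{(1)}\cdots m_i^{(j)},\qquad|\zeta_i-t\theta_i|\le V^{O(1)}R^{-j}.
$$
Evaluating this form at $(qe_i,\dots,qe_i)$ and at $(qe_i,v,\dots,v)$ shows that $q^j\zeta_i$ and $qv_i^{j-1}\zeta_i$ are integers. Since $(v_i,q)=1$, the number $k_i=q\zeta_i$ is an integer. Evaluating at $(v,\dots,v)$ gives the congruence. ∎

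## 5. Type II sums for general moduli

We now prove Proposition 3(2). Put $H=\lceil N/Q\rceil$ and $J=\max(1,Q/M)$. The hypotheses imply
$$
M\ge Q^{1-1/D}X^{\varepsilon/4},\qquad H\ge J^{D/2}X^{\varepsilon}. \tag{5.1}
$$
The first inequality holds because $Q^{1-1/D}\le X^{1/3-3\varepsilon/4}$. The second is immediate when $M\ge Q$. When $M<Q$ we have
$$J^{D/2}/H\le(Q/M)^{D/2}MQ/X.$$
The right side decreases with $M$. At $M=X^{1/3-\varepsilon/2}$ it is at most $Q^{3/2}X^{-2/3}\le X^{-\varepsilon}$, since $\vartheta_s\le4/9$.

Define
$$G_q(n)=\frac qM\sum_m\alpha(m)F_q(mn).$$
This function is supported on $[N]$. For all integers $n,x$,
$$
G_q(n+qx)=\frac qM\sum_{m:\ mn\equiv a_q\ (q)}\alpha(m)\,\phi_q\Big(\frac{mn-a_q}q+mx\Big). \tag{5.2}
$$

We write $\mathbb E_q=Q^{-1}\sum_{q\in\mathcal Q}$. Averages over $b,c$ are over residues modulo $q$. Averages over $x,y$ are over $[H]$, and averages over $h$ are over $\mathbb Z^{s+1}\cap[-H,H]^{s+1}$.

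Call $h$ *degenerate* if the $D$ integers $\omega\cdot h$, for $\omega\in\{0,1\}^{s+1}$, are not distinct. Otherwise write $\sigma(h)=(\omega\cdot h)_\omega$.

### Step 1. A pseudorandom majorant

Fix a Schwartz function $W\ge1_{[0,1]}$ with $\widehat W$ supported in $[-1,1]$. By Poisson summation, $|G_q|$ is bounded by the $q$-periodic function
$$
\nu_q(n)=\frac qM\sum_{m:\ mn\equiv a_q\ (q)}W\Big(\frac mM\Big)=1_{(n,q)=1}\sum_{|k|\le q/M}\widehat W\Big(\frac{kM}q\Big)e\Big(\frac{ka_q\bar n}q\Big). \tag{5.3}
$$
Put $\nu_q^\pm=\nu_q\pm\widehat W(0)1_{(\cdot,q)=1}$. Both $\nu_q$ and $|\nu_q^-|$ are at most $\nu_q^+$, and $\nu_q^+\ll J$.

For a tuple $\sigma$ as in Section 4, with entries $O(X)$, set
$$
\mathcal E(q,\sigma)=\frac1{q^2}\sum_{0<|k|\le q/M}\ \sum_u\big(q,\,k\cdot v(u)\big).
$$

**Lemma 9.** Each of the following is $O(X^{-\kappa})$:

- (a) $\mathbb E_q\,\mathcal E(q,\sigma)$, uniformly in $\sigma$;
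- (b) $\mathbb E_q\mathbb E_h1_{h\text{ degenerate}}\,\mathbb E_{b,c}\prod_\omega\nu_q^+(b+c\,\omega\cdot h)$;
- (c) $\mathbb E_q\mathbb E_{b,c}\|\nu_q^-(b+c\,\cdot)\|_U^D$.

*Proof.* (a) Lemma 7 and (4.1) give
$$\mathcal E(q,\sigma)\le T^{O(1)}(q,\Delta(\sigma))\,q^{D-1}M^{-D}.$$
Now use (5.1) and the bound $\mathbb E_q(q,\Delta(\sigma))\ll\tau(\Delta(\sigma))=X^{o(1)}$.

For (b) and (c), we expand products using (5.3). Since $0$ is an entry of $\sigma$, only units $b$ contribute. Substitute $c=ub$. The sum over $b$ is then a Ramanujan sum, of modulus at most $(q,k\cdot v(u))$. Hence
$$
\mathbb E_{b,c}\prod_i\nu_q^+(b+c\sigma_i)\ll1+\mathcal E(q,\sigma),\qquad\Big|\mathbb E_{b,c}\prod_i\nu_q^-(b+c\sigma_i)\Big|\ll\mathcal E(q,\sigma). \tag{5.4}
$$

(b) The $h$ that satisfy two independent relations $(\omega-\omega')\cdot h=0$ have proportion $O(H^{-2})$. They contribute $O(J^DH^{-2})$.

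The other degenerate $h$ have proportion $O(1/H)$. For these, each value $\omega\cdot h$ occurs at most twice, because a line contains at most two vertices of a cube. Bound the at most $D/2$ repeated factors by $O(J)$ each, and apply (5.4) and (a) to the rest. The contribution is $O(J^{D/2}/H)$. Both contributions are acceptable by (5.1).

(c) Expand the norm and absorb $cy$ into $b$. Use (b) for degenerate $h$, and use (5.4) and (a) for the others. ∎

### Step 2. Removing the second modulus

Let $I=\mathbb Z\cap[-8N,N]$, and write $\mathbf E=\mathbb E_q\mathbb E_{q'}\mathbb E_{n\in I}$. Cauchy–Schwarz in $n$, followed by a shift of $n$, gives
$$
\mathcal S(\alpha*\beta)^2\le\frac{M^2N}{Q^2}\sum_{q,q'}\Big|\sum_nG_q(n)\overline{G_{q'}(n)}\Big|\ll X^2\,\mathbf E\mathcal Z,
$$
where
$$\mathcal Z=\big|\mathbb E_{x,y}(G_q\overline{G_{q'}})(n+qx+q'y)\big|.$$
We must show that $\mathbf E\mathcal Z\ll T^{-2}$.

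Since $N\ge q$ and $q'$ occupies each class modulo $q$ at most once, we have the following fact.

> $(*)$ For fixed $q$ and $y$, the distribution of $(n+q'y,\,q')$ modulo $q$ is at most a constant times the uniform distribution.

Put
$$\mathfrak a_1=\|\nu_q^-(n+q'\cdot)\|_U,\qquad\mathfrak a_2=\|\nu_{q'}^-(n+q\,\cdot)\|_U.$$
By $(*)$, symmetry and Lemma 9(c), there is $\kappa_0>0$ with $\mathbf E\mathfrak a_i^D\ll X^{-2D\kappa_0}$ for $i=1,2$. The corresponding norms of $\nu_q$ and $\nu_{q'}$ are $O(1+\mathfrak a_1)$ and $O(1+\mathfrak a_2)$. By periodicity,
$$
\mathcal Z\le\mathbb E_y\nu_q(n+q'y)\cdot\mathbb E_x\nu_{q'}(n+qx)\ll(1+\mathfrak a_1)(1+\mathfrak a_2).
$$
If $\max_i\mathfrak a_i>X^{-\kappa_0}$, this is $O(X^{D\kappa_0}\max_i\mathfrak a_i^D)$. Such triples $(q,q',n)$ therefore contribute $O(X^{-\kappa})$ to $\mathbf E\mathcal Z$.

Now fix a triple with $\mathfrak a_1,\mathfrak a_2\le X^{-\kappa_0}$, and put
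$$\mathcal U(x)=\|G_q(n+qx+q'\cdot)\|_U.$$
By (5.2), the function $y\mapsto G_{q'}(n+qx+q'y)$ is a linear combination of members of $\Psi_s(d,T)$ restricted to progressions. The absolute values of the coefficients sum to at most $\nu_{q'}(n+qx)$. Lemma 4 with $\delta=T^{-2}$, followed by Hölder's inequality, gives
$$
\mathcal Z\ll T^{-2}+T^{O(1)}\big(\mathbb E_x\nu_{q'}(n+qx)\,\mathcal U(x)^D\big)^{1/D}. \tag{5.5}
$$

We next remove the weight $\nu_{q'}$. Write $n_\omega=n+q'(y+\omega\cdot h)$. By (5.2),
$$
\mathcal U(x)^D=\frac1{H^{s+2}}\sum_{y,h}\Big(\frac qM\Big)^D\sum_{\substack{m\in[M]^D\\ m_\omega n_\omega\equiv a_q\ (q)\ \forall\omega}}\ \prod_\omega\mathcal C^{|\omega|}\big(\alpha(m_\omega)\phi_q(r_\omega+m_\omega x)\big). \tag{5.6}
$$
Here $(y,h)$ runs over the cubes contained in $[H]$, and the integers $r_\omega$ do not depend on $x$. The total weight of the terms in (5.6) is at most $\|\nu_q(n+q'\cdot)\|_U^D$, which is $O(1)$ for our triple.

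As a function of $x$, each product in (5.6) is $T^{O(1)}$ times a member of $\Psi_s(Dd,T^{O(1)})$ restricted to a progression. We have $\mathbb E_x|\nu_{q'}^-(n+qx)|\ll1$ and $\mathfrak a_2\le X^{-\kappa_0}$. So Lemma 4, with $\delta$ a sufficiently small positive power of $1/X$, gives
$$
\big|\mathbb E_x\nu_{q'}^-(n+qx)\,\mathcal U(x)^D\big|\ll X^{-\kappa}.
$$
Since $\nu_{q'}\le\nu_{q'}^-+\widehat W(0)$ and $\mathcal U\ge0$, we conclude from (5.5) that
$$
\mathbf E\mathcal Z\ll T^{-2}+T^{O(1)}\,\Xi^{1/D},\qquad\Xi:=\mathbf E\,\mathbb E_x\,\mathcal U(x)^D.
$$
In $\Xi$ we have restored all triples, by positivity. It now suffices to prove that $\Xi\ll1/Y$, where $Y$ is a sufficiently large fixed power of $T$.

### Step 3. Passing to lattices

Let $\mathcal B_q$ be the set of $m\in[M]^D$ for which there are integers $r_\omega$ with
$$
\Big|\mathbb E_x\prod_\omega\mathcal C^{|\omega|}\phi_q(r_\omega+m_\omega x)\Big|\ge1/Y .
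$$
Insert (5.6) into $\Xi$. The terms with $m\notin\mathcal B_q$ contribute $O(1/Y)$, because $\mathbf E(1+\mathfrak a_1)^D\ll1$. Degenerate $h$ contribute $O(X^{-\kappa})$, by $(*)$ and Lemma 9(b).

For the remaining terms, use $(*)$ to replace $n_\omega$ by $b+c\,\omega\cdot h$. Put $c=ub$, and define $v(u)$ using the tuple $\sigma(h)$. The congruences in (5.6) become
$$b\equiv a_q\overline{m_0},\qquad m\equiv m_0v(u)\pmod q.$$
Thus $m$ determines $b$, and $m$ lies in the lattice $L_u=\mathbb Zv(u)+q\mathbb Z^D$. With $\ell=q^{1-1/D}$, we obtain
$$
\Xi\ll\frac1Y+\mathbb E_q\mathbb E_h1_{h\text{ nondegenerate}}\ \frac1q\sum_u\rho(u),\qquad\rho(u)=\Big(\frac\ell M\Big)^D|\mathcal B_q\cap L_u|. \tag{5.7}
$$

The dual lattice of $L_u$ is $\{k/q:k\in\mathbb Z^D,\ q\mid k\cdot v(u)\}$. Majorizing $[M]^D$ by $\prod_\omega W(m_\omega/M)$ and applying Poisson summation gives
$$
\rho(u)\ll1+\#\{k:0<|k|\le q/M,\ q\mid k\cdot v(u)\}.
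$$
Applying $q^{-1}\sum_u$ to the last count gives at most $\mathcal E(q,\sigma(h))$. By Lemma 9(a), we may therefore discard from (5.7), for each $q$, any set of pairs $(h,u)$ of measure $O(1/Y)$. We discard two such sets.

First, for $\omega\ne\omega'$, the form $(\omega-\omega')\cdot h$ has size $O(H)$ and takes each value with probability $O(1/H)$. Also $\sum_{z\in[Z]}(q,z)\le Z\tau(q)$. So the form is nonzero and has gcd with $q$ exceeding $Y^2$ with probability $O(1/Y)$. Discarding these $h$, we may assume that
$$(q,\Delta(\sigma(h)))\le Y^{D^2}. \tag{5.8}$$

Second, discard those $u$ for which $q\mid k\cdot v(u)$ for some $k$ with $0<|k|\le q^{1/D}/Y_1$. By Lemma 7, (4.1) and (5.8), there are at most $Y^{O(1)}q/Y_1^D$ of them. This is at most $q/Y$ for a suitable $Y_1=Y^{O(1)}$.

For each retained $u$, all nonzero vectors of the dual lattice have length at least $1/(Y_1\ell)$. By Mahler's transference theorem and basis reduction [C, Chapters V and VIII], $L_u$ has a basis of vectors of length $O(Y_1\ell)$. Since $M/\ell\gg X^{\varepsilon/4}$, it follows also that $\rho(u)\ll1$.

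### Step 4. Conclusion

It remains to show, for each $q$ and each retained $h$, that
$$\sum_{u\text{ retained}}\rho(u)<q/Y.$$
Suppose not. Apply Lemma 6 to each $m\in\mathcal B_q$, and pigeonhole over $j$ and the frequencies. We find $j$ and $(\theta_\omega)$ such that, with $V=V_j$,
$$\max_\omega\operatorname{ht}_j(\theta_\omega)>V^C. \tag{5.9}$$
Moreover, for at least $qV^{-O(1)}$ retained values of $u$, the inequality $\|\sum_\omega\theta_\omega m_\omega^j\|\le VH^{-j}$ holds at $V^{-O(1)}(M/\ell)^D$ or more points of $L_u\cap[M]^D$.

Apply Lemma 8, with $V^{O(1)}$ in place of $V$, to each of these $u$. At least $qV^{-O(1)}$ of them give the same $t$. They then also give the same vector $k$, since $k_\omega$ is the integer nearest to $qt\theta_\omega$. So the congruence
$$\sum_\omega k_\omega v_\omega(u)^j\equiv0\pmod q$$
has at least $qV^{-O(1)}$ solutions.

By Lemma 7 and (5.8), the integer $t'=q/(q,k)$ is at most $V^{O(1)}$. Hence $\|t't\theta_\omega\|\le V^{O(1)}R^{-j}$ for all $\omega$, and all the heights are at most $V^{O(1)}$. This exponent is independent of $C$, so for large $C$ we contradict (5.9). Proposition 3(2) follows. ∎

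## 6. Type II sums for smooth moduli

We will keep a divisor $q_0$ of $q$ outside Cauchy–Schwarz. The resulting argument cannot detect frequencies close to $q_0^{-j}\mathbb Z$. The next lemma lets us choose $q_0$ so that all such frequencies have small height.

**Lemma 10.** Let $q\in[Q,2Q)$ be $T$-regular and $X^\eta$-smooth. Let $\gamma\in\mathbb R^d$, $1\le j\le s$ and $2\le U\le X^{o(1)}$. For $n\mid q$ put
$$
S(n)=\{\xi\in\mathbb Z^d:|\xi|\le U,\ \operatorname{dist}(\xi\cdot\gamma,\,n^{-j}\mathbb Z)\le UR^{-j}\}.
$$
Then every $n\mid q$ has a divisor $n^*\ge nX^{-2d\eta}$ such that $\operatorname{ht}_j(\xi\cdot\gamma)\le d!\,U^{d+1}$ for all $\xi\in S(n^*)$.

*Proof.* Put $U_1=d!\,U^d$. Suppose that $n^*=n$ does not work. Then for some $\xi\in S(n)$, the number $\xi\cdot\gamma$ lies within $UR^{-j}$ of a reduced fraction $b/n_0$ with $n_0\mid n^j$ and $n_0>U_1$.

Choose a minimal set $\Pi$ of primes such that the $\Pi$-part of $n_0$ exceeds $U_1$. The product of these primes is at most $U_1X^\eta$. Remove the $\Pi$-part from $n$ to obtain $n'$. By regularity, $n/n'\le TU_1X^\eta\le X^{2\eta}$. Also $S(n')\subset S(n)$.

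We claim that $\xi$ is not in the linear span of $S(n')$. If it were, Cramer's rule would give $z\xi=\sum_{i\le d}z_i\xi_i$, with $\xi_i\in S(n')$ and integers satisfying $0<|z|\le U_1$ and $|z_i|\le U_1$. Then
$$\operatorname{dist}\big(zb/n_0,\ (n')^{-j}\mathbb Z\big)\le(d+1)U_1UR^{-j}<q^{-j}.$$
All these fractions lie in $q^{-j}\mathbb Z$, so the distance is zero. Hence the $\Pi$-part of $n_0$ divides $z$, which is impossible.

Replacing $n$ by $n'$ therefore lowers the dimension of the span of $S(n)$. The process stops after at most $d$ steps. ∎

**Proof of Proposition 3(3).** Put $Y=T^9$, and let $V_j$ be as in Lemma 6. Let $C_2=C_2(s,d,\varepsilon)$ be the constant that arises in (6.3) below. It depends neither on $C$ nor on the choice of divisors. We take $C$ large in terms of $C_2$.

*Choice of divisors.* For each $q\in\mathcal Q$, apply Lemma 10 successively for $j=1,\dots,s$, with $\gamma=\gamma_j(\phi_q)$ and $U=V_j^{C_2+1}$. This gives $q^*\mid q$ with
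$$q^*\ge qX^{-2sd\eta}=qX^{-\varepsilon/2}.$$
For every $q_0\mid q^*$, every $\theta\in\Theta_j(\phi_q)$ and every positive integer $t\le V_j^{C_2}$, we then have
$$
\|tq_0^j\theta\|\le V_j^{C_2}(q_0/R)^j\quad\Longrightarrow\quad\operatorname{ht}_j(\theta)\le t\,d!\,U^{d+1}\le V_j^C. \tag{6.1}
$$

Put $Q_0=\max(1,MQ^2X^{\varepsilon/4-1})$. Since $MQ\le X^{1-\varepsilon}$, we have $Q_0\le q^*$. By smoothness, we can assign to each $q$ a divisor $q_0\mid q^*$ with $Q_0\le q_0\le Q_0X^\eta$. Then
$$
M/q_0\ge X^\varepsilon,\qquad H:=\lceil Nq_0/Q^2\rceil\ge X^{\varepsilon/4}.
$$

*Cauchy–Schwarz.* Fix $q_0$ and put $Q_1=2Q/q_0$. Let $q=q_0q_1$ and $q'=q_0q_1'$ run over the moduli assigned to $q_0$. Define $G_q$ as in Section 5. By Cauchy–Schwarz, these moduli contribute $O(X\Sigma^{1/2}/q_0)$ to $\mathcal S(\alpha*\beta)$, where
$$
\Sigma=\frac1{NQ_1^2}\sum_{q_1,q_1'}\Big|\sum_nG_q(n)\overline{G_{q'}(n)}\Big|.
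$$
Since $\sum1/q_0\ll\mathcal L\le T$, it suffices to prove that $\Sigma\ll T^{-4}$.

Shift $n$ by $q_0q_1q_1'x$, average over $x\in[H]$, and use (5.2). The shifts are $O(N)$. The congruences $mn\equiv a_q\pmod q$ and $m'n\equiv a_{q'}\pmod{q'}$ have $O(N/[q,q'])$ solutions $n=O(N)$. They have none unless $ma_{q'}\equiv m'a_q$ modulo $(q,q')$. Therefore
$$
\frac1N\Big|\sum_nG_q(n)\overline{G_{q'}(n)}\Big|\ll\frac{(q,q')}{M^2}\sum_{\substack{m,m'\in[M]\\ ma_{q'}\equiv m'a_q\ ((q,q'))}}\Omega, \tag{6.2}
$$
where
$$\Omega=\max_{r,r'\in\mathbb Z}\big|\mathbb E_{x\in[H]}\,\phi_q(r+mq_1'x)\overline{\phi_{q'}(r'+m'q_1x)}\big|.$$

The right side of (6.2) is $O(1+(q_1,q_1')q_0/M)$. So the pairs with $(q_1,q_1')>T^5$ contribute $O(T^{-5}+\mathcal Lq_0/M)$ to $\Sigma$. It follows that
$$
\Sigma\ll T^{-4}+\frac{T^5q_0}{Q_1^2M^2}\sum\Omega,
$$
where the sum runs over the $O(Q_1^2M^2/q_0)$ quadruples $(q_1,q_1',m,m')$ with $ma_{q'}\equiv m'a_q\pmod{q_0}$. We are done unless $\Omega\ge1/Y$ for at least $Q_1^2M^2/(q_0Y)$ quadruples. Assume this.

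*The contradiction.* The dilations $mq_1'$ and $m'q_1$ are at most $8R/H$. So for each of these quadruples, Lemma 6 gives $j$, $\theta\in\Theta_j(\phi_q)$ and $\theta'\in\Theta_j(\phi_{q'})$ with
$$
\|\theta(mq_1')^j+\theta'(m'q_1)^j\|\le V_jH^{-j},
$$
where one of $\theta,\theta'$ has height greater than $V_j^C$.

By symmetry and pigeonholing, we may fix $j$, $q_1$ and $\theta$ such that, with $V=V_j$, we have $\operatorname{ht}_j(\theta)>V^C$ and at least $V^{-O(1)}Q_1M^2/q_0$ triples $(q_1',m,m')$ remain. For at least $V^{-O(1)}Q_1$ values of $q_1'$, we may further fix $\theta'$ and $m'$ so that at least $V^{-O(1)}M/q_0$ values of $m$ remain. These $m$ lie in a single class modulo $q_0$.

Applying Lemma 5 along this class gives $t_1\le V^{O(1)}$ with
$$
\|t_1\theta q_0^j(q_1')^j\|\le V^{O(1)}(HM/q_0)^{-j}.
$$
Pigeonhole $t_1$, and apply the monomial case of Lemma 5 in the variable $q_1'$. Since $HMQ_1\asymp R$, we obtain a positive integer $t$ with
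$$
t\le V^{C_2},\qquad\|tq_0^j\theta\|\le V^{C_2}(q_0/R)^j. \tag{6.3}
$$
By (6.1), $\operatorname{ht}_j(\theta)\le V^C$. This is a contradiction. ∎

## 7. Proofs of Theorems 1 and 2

**Lemma 11.** There is $B'=B'(s,d,\varepsilon)$ with the following property. Consider a $(T,B')$-family with $T\le\exp(\mathcal L^{1/3})$. Suppose that either $Q\le X^{\vartheta_s-\varepsilon}$ or all its moduli are $X^\eta$-smooth. Then $\mathcal S(f)\ll XT^{-3}$ for $f\in\{\mu,\lambda,\Lambda,\Lambda^\sharp\}$.

*Proof.* All functions below are restricted to $[X]$. For any function $E$, Cauchy–Schwarz gives
$$
\mathcal S(E)^2\le\sum_n|E(n)|^2\sum_{q,q'\in\mathcal Q}\Big(\frac X{[q,q']}+1\Big)\ll X\mathcal L\sum_n|E(n)|^2 .
$$
So we may ignore $E$ whenever $\sum|E(n)|^2\ll XT^{-7}$. Call such a function *negligible*.

Let $f\in\{\mu,\lambda,\Lambda\}$, and let the subscripts $\le$ and $>$ denote truncation at $X^{1/3}$. Vaughan's identity is
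$$
f=f_\le+\mu_\le*(f*1)-(\mu_\le*f_\le)*1+\mu_>*(f_>*1).
$$
The first term is negligible. For $f=\mu$ or $\lambda$ the second is also negligible, since it is bounded by $\tau$ and supported on $O(X^{2/3})$ integers. For $f=\Lambda$ the second term is $\mu_\le*\log$. The formula $\log n=\int_1^X1_{n>y}\,dy/y$ reduces it to Type I sums. The part of the third term in which the argument of $\mu_\le*f_\le$ is at most $X^{1/3}$ is also of Type I.

In the remaining convolutions both variables are at most $X^{2/3}$. Split according to whether the first variable exceeds $X^{1/2}$. In each piece, a specified variable is then at most $X^{1/2}$. If that variable is at most $X^{1/3-\varepsilon/2}$, the product is at most $X^{1-\varepsilon/2}$, so these terms are negligible. The other terms lie in our Type II range.

For $\Lambda^\sharp$, write $1_{(n,\mathcal P)=1}=\sum_{m\mid(n,\mathcal P)}\mu(m)$. The terms with $m\le X^{1/3}$ are of Type I. By Rankin's trick, the number of $n\le X$ that have a larger divisor $m\mid\mathcal P$ is at most
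$$
X^{1-1/(3\log w)}\prod_{p\le w}(1+3/p)\ll X\exp(-\mathcal L^{4/5}).
$$
The remainder is $O(\mathcal L\tau(n))$, so it is negligible by Cauchy–Schwarz and the fourth moment of $\tau$.

After dyadic decomposition we have $O(\mathcal L)$ convolutions, with coefficients $O(\mathcal L\tau)$. Let $T_1$ be a large fixed power of $T$. Delete the coefficients at which $\tau>T_1$, leaving the smooth variable of each Type I sum untouched. The error is $O(\mathcal L^{O(1)}\tau(n)^4/T_1)$, which is negligible. The remaining coefficients are $O(\mathcal LT_1)$.

Finally, a $(T,B')$-family is a $(T^{C_3},B'/C_3)$-family for any fixed $C_3\ge1$. Apply Proposition 3 with $T^{C_3}$ in place of $T$, taking $C_3$ large and $B'=C_3B$. ∎

We now prove both theorems together. From here on, constants may also depend on $A$. Put $K=\mathcal L^{2A+10}$, and note that $|f|\ll\mathcal L$ on $[X]$.

The sum of $1/q$ over those $q\le X$ that are not $K$-regular is $O(\mathcal L^2/K+\mathcal L/K^{1/2})$. These moduli may therefore be discarded.

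For each remaining $q$, choose $a_q$, $y_q$ and $\psi_q$ attaining at least half of $\mathcal D_f(q)$. Write $n=qr+a_q$. The term $r=0$ contributes $O(\mathcal L)$ for each $q$ and may be dropped. Divide the moduli into dyadic ranges $[Q,2Q)$, apply (N4) to $\psi_q$ with parameters $K$ and $B'$, and group the moduli by the resulting value of $T$. There are $O(\mathcal L^2)$ groups, and in each of them $K\le T\le\mathcal L^{O(1)}$.

Fix a group. The error term in (N4) contributes $O(X\mathcal L/K)$. For each $q$, take the minor piece that contributes most, restricted to $qr+a_q\le y_q$. These pieces form a $(T,B')$-family. By Lemma 11, all the minor pieces together contribute $O(T^2\cdot XT^{-3})=O(X/K)$.

For the constants $c_P$, it suffices to prove that
$$
\sum_{Q\le q<2Q}\max_P\Big|\sum_{r\in P}f(qr+a_q)\Big|\ll\frac X{TK}, \tag{7.1}
$$
where $P$ runs over progressions in $[(X-a_q)/q]$ of step $t\le T$.

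We use the classical Bombieri–Vinogradov theorem [IK, Chapter 17]. For $f_0\in\{\mu,\lambda,\Lambda\}$ and every $A_1$, it states that
$$
\sum_{k\le X^{1/2-\varepsilon/2}}\max_{y\le X}\max_{(a,k)=1}\Bigg|\sum_{\substack{n\le y\\ n\equiv a\ (k)}}f_0(n)-1_{f_0=\Lambda}\frac y{\varphi(k)}\Bigg|\ll_{A_1}X\mathcal L^{-A_1}. \tag{7.2}
$$
The integers $qr+a_q$ with $r\in P$ fill a residue class modulo $qt$ within an interval. The gcd $n_0$ of this class with $qt$ is coprime to $q$, so it divides $t$.

*The cases $f=\lambda$ and $f=\mu$.* Write $n=n_0n'$, so that
$$\lambda(n)=\lambda(n_0)\lambda(n'),\qquad\mu(n)=\mu(n_0)\mu(n')1_{(n',n_0)=1}.$$
For $\lambda$ we obtain one reduced class modulo $qt/n_0$. For $\mu$ we obtain at most $T$ reduced classes modulo $qt$. Each modulus arises from at most $T$ values of $q$, so (7.2) gives (7.1).

*The case $f=\Lambda-\Lambda^\sharp$.* Choose $A'$ so large that $w\ge\mathcal LTK$. This is possible because the upper bound for $T$ does not depend on $w$.

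If $n_0>1$, then $\Lambda^\sharp$ vanishes on the class and $\Lambda$ sums to $O(\mathcal L)$. If $n_0=1$, the fundamental lemma of the sieve [IK, Chapter 6] shows that the sum of $\Lambda^\sharp$ over the class, in an interval of length $y$, is
$$
\frac y{qt}\prod_{\substack{p\mid qt\\ p\le w}}\Big(1-\frac1p\Big)^{-1}\big(1+O(e^{-\sqrt{\mathcal L}})\big)+O(X^{1/5})=\frac y{\varphi(qt)}\Big(1+O\Big(\frac{\mathcal L}w\Big)\Big)+O(X^{1/5}).
$$
Comparing this with (7.2), and using $\sum_{Q\le q<2Q}1/\varphi(q)\ll1$, gives (7.1).

Each group therefore contributes $O(X\mathcal L/K)$. The total is $O(X\mathcal L^3/K)=O(X\mathcal L^{-A})$, which proves Theorems 1 and 2. ∎

## References

[BFI] E. Bombieri, J. B. Friedlander and H. Iwaniec, *Primes in arithmetic progressions to large moduli*, Acta Math. 156 (1986).

[C] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

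[CFZ] D. Conlon, J. Fox and Y. Zhao, *A relative Szemerédi theorem*, Geom. Funct. Anal. 25 (2015).

[GT1] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012), 465–540.

[GT2] B. Green and T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012), 541–566.

[GT3] B. Green and T. Tao, *The primes contain arbitrarily long arithmetic progressions*, Ann. of Math. 167 (2008).

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[M] K. Matomäki, *A Bombieri–Vinogradov type exponential sum result with applications*, J. Number Theory 129 (2009).

[S] X. Shao, *Gowers norms of multiplicative functions in progressions on average*, Algebra Number Theory 11 (2017); arXiv:1607.01814.

[ST] X. Shao and J. Teräväinen, *The Bombieri–Vinogradov theorem for nilsequences*, Discrete Analysis 2021:21; arXiv:2006.05954.

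[TT] T. L. Todorova and D. I. Tolev, *On the distribution of $\alpha p$ modulo one for primes $p$ of a special form*, Math. Slovaca 60 (2010).

[TZ] T. Tao and T. Ziegler, *Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors*, Discrete Analysis 2016:13.
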